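\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\ra}{\rightarrow}
\newcommand{\gr}{\operatorname{gr}}

\title[Free actions on products of odd spheres]{Free actions on products of odd spheres with few distinct dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rank conjecture asserts that if $(\Z/p)^r$ acts freely on a product of $k$ spheres, then $r\le k$. For odd $p$ and spheres of a single dimension this is a theorem of Adem and Browder. In this paper we will consider products of odd spheres in which $\ell$ distinct dimensions occur, and we will prove the conjecture for all primes $p>2^{\ell+1}$. The number of spheres, their dimensions and the action on homology are arbitrary. We will first construct a model of the $E_\infty$-algebra of cochains on the Borel construction and read off from it one polynomial for each sphere. Then we will show that every common zero of these polynomials lies in the support of the equivariant cohomology. The main result is a lower bound for the rank of the isotropy groups of an arbitrary action, of which the inequality $r\le k$ is a special case.
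\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be a prime, $G:=(\Z/p)^r$ and $X$ be a finite dimensional $G$-CW complex which is homotopy equivalent to a product of spheres
\begin{equation}\label{product}
S^{n_1}\times S^{n_2}\times\dots\times S^{n_k}.
\end{equation}
If all $n_i$ are odd, then $(\Z/p)^k$ acts freely on (\ref{product}) by rotating the factors. The \textit{rank conjecture} (see \cite{AB} and \cite[Conjecture 1.2]{Ha}) predicts that one cannot do better, i.e. that $r\le k$ whenever $G$ acts freely on $X$. It goes back to the work of Smith \cite{Sm}, Conner \cite{Co} and Heller \cite{He} on one and two spheres.

For $p=2$, the conjecture was recently proved for finite complexes by VandeBogert \cite{V}. The same paper announces an inequality, obtained with Walker, which for odd $p$ gives the weaker bound $r\le k(p-1)/\log_2p$. From now on $p$ is odd. If $n_1=\dots=n_k$, then the conjecture was proved by Carlsson \cite{Ca} (see also \cite{B}) for actions which are trivial on integral homology, and by Adem and Browder \cite{AB} in general. For spheres of different dimensions, Hanke \cite{Ha} proved it when $p>3(n_1+\dots+n_k)$, and Okutan and Yal\c{c}\i n \cite{OY} proved it when all $n_i$ exceed a bound which depends on $G$, $k$ and the differences $n_i-n_j$. Both hypotheses become more restrictive as $k$ grows. For instance, these results give no odd prime at which the conjecture holds for all the products $(S^m)^a\times(S^n)^b$ with $m$ and $n$ odd.

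We will show that every prime $p\ge11$ has this property. More generally, assume that all $n_i$ are odd and that they take $\ell$ distinct values. Then we will prove (see Theorem \ref{main theorem}) that
\begin{equation}\label{result}
r\le k\quad\text{for every free action, provided that}\quad p>2^{\ell+1}.
\end{equation}
The bound on $p$ involves neither the number of spheres nor their dimensions, and nothing is assumed about the action on homology. Thus, for each $\ell$ and outside an explicit finite set of primes, the theorem of Adem and Browder extends from one odd dimension to $\ell$ odd dimensions.

The outline of the proof is that of Halperin's theorem \cite{H} on free torus actions, which is also the outline of \cite{Ha}. In a commutative model of the Borel construction, each odd sphere contributes one generator. The part of its differential that contains no odd generator is a polynomial, and Krull's theorem bounds the codimension of the common zero set of these polynomials. The difficulty is that cochains with coefficients in $\F_p$ have no commutative model. Hanke overcomes this by tame homotopy theory, which works in a range of degrees proportional to $p$, and this is where his hypothesis comes from.

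We will instead keep the whole $E_\infty$-structure. The model then has infinitely many additional generators, which kill the Steenrod operations, and we have no control over the polynomials that appear in their differentials. The point is that no control is needed. We will define a filtration in which the odd generators have degree between $0$ and $1$ and all the additional generators have degree at most $-1$. Over a common zero of the $k$ polynomials that come from the spheres, the differential raises this filtration by at least one, and this prevents the unit from being a coboundary. The only terms which constrain the choice of degrees are products of two odd generators, and they lead to the bound on $p$.

Let us say plainly what is not proved here. We do not settle the rank conjecture in full, as the argument does not treat even dimensional spheres and requires the lower bound on $p$. That bound can be improved when the dimensions are close to each other, see Example \ref{example height}.

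The main results are the following. In Theorem \ref{thm support} we will bound from below the Krull dimension of the equivariant cohomology of a space whose mod $p$ cohomology is an exterior algebra. In Theorem \ref{main theorem} we will deduce that, under the assumptions of (\ref{result}) on $p$ and the dimensions, every action of $G$ on $X$ has an isotropy group of rank at least $r-k+(p-3)s$, where $s$ is the rank of the image of $G$ in the automorphism group of $H^\ast(X;\Z)$.

\bigskip

\begin{center}
\textbf{Notation}
\end{center}
$\F$ an algebraic closure of $\F_p$, the coefficient field unless stated otherwise\\
$N^\ast(X)$ the normalized (singular) cochains of $X$\\
$\Sigma_m$ the symmetric group on $m$ letters\\
$S(U)$ the free graded commutative algebra on $U$\\
$Q_G$ the coinvariants of a $G$-module $Q$

\section{Resolutions of free commutative algebras}\label{section resolutions}
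In Section \ref{section operad} we will recall the operad which acts on cochains. In Section \ref{section one generator} we will resolve a free graded commutative algebra over this operad and estimate the degrees of the generators of the resolution.

\subsection{The Barratt--Eccles operad}\label{section operad}
Let $\cE$ be the Barratt--Eccles operad over $\F$. The complex $\cE(m)$ is the normalized bar resolution of the trivial $\Sigma_m$-module, so it consists of free $\F\Sigma_m$-modules in homological degrees $\ge0$. We have $\cE(0)=\cE(1)=\F$, and the part of degree zero is the associative operad. In particular, an $\cE$-algebra has an associative product and a unit. A graded commutative algebra is an $\cE$-algebra on which all operations of positive degree vanish. We need two facts from \cite{BF}:
\begin{enumerate}[(I)]
\item the normalized cochains of a simplicial set form an $\cE$-algebra in a natural way, the product being the cup product, and
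\item the diagonal of $\cE$ makes a tensor product of $\cE$-algebras into an $\cE$-algebra.
\end{enumerate}

An $\cE$-algebra is \textit{quasi-free} if, after forgetting the differential, it is of the form
$$\cE(W)=\bigoplus_{m\ge0}\cE(m)\otimes_{\Sigma_m}W^{\otimes m}.$$
The coproduct of $\cE(W)$ and $\cE(W')$ is $\cE(W\oplus W')$. In this section, each quasi-free algebra carries an additional grading by \textit{length}, which is preserved by the differential and for which the generators have positive length. We will use the following well known K\"unneth formula (compare \cite{M}).

\begin{lemma}\label{lemma kunneth}
The product $\cE(W)\otimes\cE(W')\ra\cE(W\oplus W')$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The differential does not decrease the number of factors from $W\oplus W'$, and the corresponding filtration is finite in each length. On the associated graded complexes, the map is obtained by tensoring the maps $\cE(m)\otimes\cE(m')\ra\cE(m+m')$ with $W^{\otimes m}\otimes W'^{\otimes m'}$ over $\Sigma_m\times\Sigma_{m'}$. These maps are morphisms between free resolutions of the trivial module, and hence equivariant homotopy equivalences.
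\end{proof}

\subsection{Degrees of the generators}\label{section one generator}
The resolutions below have an \textit{internal degree} and a \textit{resolution degree} $\rho\ge0$. Their difference is the cohomological degree, which governs all signs. An operation of homological degree $i$ has $\rho=i$ and internal degree zero, the differential $\partial$ lowers $\rho$ by one, and the algebra being resolved has $\rho=0$. The next lemma is a vanishing line for $E_\infty$-cells of the kind studied in \cite{GKR}. We include a direct proof.

\begin{lemma}\label{lemma cells}
Let $v$ be a variable of length one. Put $j:=1$ if its degree is odd and $j:=2$ if its degree is even. There is a quasi-free algebra $(\cE(W(v)),\partial)$ with a quasi-isomorphism of $\cE$-algebras $\cE(W(v))\ra S(v)$ such that the spaces $W_n(v)$ of generators of length $n$ satisfy:
\begin{enumerate}[(a)]
\item $W_1(v)=\F v$ and $W_n(v)=0$ for $1<n<p$,
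\item $\partial W_n(v)$ lies in the subalgebra generated in lengths $<n$, and
\item $W_n(v)$ is concentrated in resolution degrees $\rho\ge j(n-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $W_n=W_n(v)$ and start with $W_1=\F v$. The map $\cE(W_{<n})\ra S(v)$ is surjective on homology, and we choose $W_n$ so that $\partial$ maps it isomorphically onto a space of cycles representing the kernel on homology in length $n$. This gives a quasi-isomorphism which satisfies (b). If $n<p$, then $\Sigma_n$ has no higher homology over $\F$, and (a) follows.

To prove (c), consider the pointed simplicial sphere $T:=\Delta^j/\partial\Delta^j$. For a pointed set $T'$, let $\widetilde\F[T']$ be the vector space spanned by $T'$ modulo the base point. We take in simplicial degree $q$ the coproduct of copies of the augmented algebra $\cE(W)$ indexed by $T_q\setminus\{\ast\}$. This is a simplicial algebra $\cE(W\otimes\widetilde\F[T])$, and by Lemma \ref{lemma kunneth} it is levelwise quasi-isomorphic to $S(v\otimes\widetilde\F[T])$. Let $C$ be the total complex of its part of length $n$, graded by the sum of $\rho$ and the simplicial degree.

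We claim that $C$ has no homology below degree $jn$. If $v$ is odd, then $C$ computes the homology of $\Lambda^n\widetilde\F[T]$. As $\widetilde\F[T_q]$ has dimension $q$, this complex vanishes below degree $n$. If $v$ is even, then $C$ computes the reduced homology of $T^{\wedge n}/\Sigma_n$, whose realization is $\C P^n/\C P^{n-1}=S^{2n}$. This proves the claim.

Now filter $C$ by the number $m$ of factors from $W\otimes\widetilde\F[T]$. Since $\cE(m)$ is $\Sigma_m$-free, the $m$-th graded piece is filtered by non-negative shifts of the complexes
$$W_{l_1}\otimes\dots\otimes W_{l_m}\otimes\widetilde\F[T^{\wedge m}],\qquad l_1+\dots+l_m=n.$$
If $m\ge2$, then by induction on $n$ their homology lies in degrees at least $\sum_ij(l_i-1)+jm=jn$. By the long exact sequence, the quotient $W_n\otimes\widetilde\F[T]$ of $C$, which corresponds to $m=1$, has no homology below degree $jn$ either. Its homology is $W_n$ shifted up by $j$, which gives (c).
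\end{proof}

Let now $S$ be the free graded commutative algebra on a finite set of variables. We put
\begin{equation}\label{resolution}
M:=\cE\Big(\bigoplus_vW(v)\Big),
\end{equation}
where $v$ runs over the variables, and we fix homogeneous bases of the spaces $W_n(v)$, with $v$ as the basis of $W_1(v)$. The basis vectors will be called \textit{generators}, and those with $n\ge p$ will be called \textit{higher generators}. By Lemma \ref{lemma kunneth}, the algebra map $\pi:(M,\partial)\ra S$ is a quasi-isomorphism. Both algebras are graded by the length in each variable separately. As we work over a field, there are linear maps $\iota:S\ra M$ and $h:M\ra M$ which preserve all these lengths, such that $\iota$ preserves $\rho$, $h$ raises $\rho$ by one, $\iota(1)=1$ and
\begin{equation}\label{contraction}
1-\iota\pi=\partial h+h\partial,\qquad h\partial h=h.
\end{equation}

\section{A model of the Borel construction}\label{section model}
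In this section and in Sections \ref{section height}--\ref{section support}, $X$ is a $G$-space such that $H^\ast(X)$ is an exterior algebra on finitely many classes of odd degree. We denote by
$$d_1<d_2<\dots<d_\ell$$
the degrees which occur, and we fix a set $Y$ of homogeneous generators. We also fix a subgroup $K\subset G$ of rank $e$ which acts trivially on $H^\ast(X)$. Then
$$S:=H^\ast(BK)\otimes H^\ast(X)$$
is the free graded commutative algebra on classes $a_1,\dots,a_e$ of degree one, classes $x_1,\dots,x_e$ of degree two and the classes $y\in Y$. We let $M$ be its resolution (\ref{resolution}). In Section \ref{section weight} we will filter the cochains of the Borel construction so that the associated graded algebra is equivalent to $S$. In Section \ref{section perturbation} we will perturb the differential of $M$ to obtain a model of these cochains.

\subsection{The weight filtration}\label{section weight}
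Let $EK$ be a free contractible simplicial $K$-set which is finite in each degree. The $\cE$-algebra
$$A:=\big(N^\ast(EK)\otimes N^\ast(X)\big)^K$$
computes $H^\ast_K(X)$. As $G$ is abelian, it acts on $A$ through the second factor. This action is by algebra automorphisms which fix the subalgebra $N^\ast(BK)$.

We grade $S$ and $M$ by \textit{weight}. The weights of the variables are
$$\omega(a_i):=1,\qquad\omega(x_i):=2,\qquad\omega(y):=3\deg y,$$
a generator in $W_n(v)$ has weight $n\omega(v)$, and operations have weight zero. We denote by $F_tM$ the span of the elements of weight at most $t$.

\begin{lemma}\label{lemma filtration}
There is an exhaustive $G$-invariant filtration $0=F_{-1}A\subset F_0A\subset\dots$ by subcomplexes which is compatible with the operations of $\cE$, together with a surjective $G$-equivariant quasi-isomorphism of $\cE$-algebras $\kappa:\gr^FA\ra S$ which maps $\gr_t^FA$ to the part of weight $t$. A cocycle of degree $m$ in $N^\ast(BK)$ lies in $F_mA$, and $\kappa$ sends it to its cohomology class.
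\end{lemma}

\begin{proof}
Let $\tau^{\le n}N^\ast(X)$ consist of the cochains of degree $<n$ and the cocycles of degree $n$, and put
$$A_j:=\big(N^\ast(EK)\otimes\tau^{\le\lfloor j/2\rfloor}N^\ast(X)\big)^K.$$
This filtration is compatible with the operations. The $E_1$-term of its spectral sequence is the algebra $S$, with $H^\ast(BK)\otimes H^n(X)$ in filtration $2n$, and so the differential on $E_1$ vanishes. Let $F$ be the d\'ecalage of this filtration, which in degree $m$ is
$$F_tA^m:=\{b\in A^m_{t-m}:\ db\in A_{t-m-1}\}.$$
By \cite[1.3.3 and 1.3.4]{D}, sending $b$ to its class in $H^m(A_{t-m}/A_{t-m-1})$ defines a surjective quasi-isomorphism $\kappa:\gr^FA\ra E_1=S$. Clearly $F$ and $\kappa$ are compatible with the product.

Let $\theta$ be an operation of degree $i\ge1$, let $b_\alpha\in F_{t_\alpha}A^{m_\alpha}$ and put $t:=\sum t_\alpha$, $m:=\sum m_\alpha$. The element $\theta(b_1,b_2,\dots)$ has degree $m-i$, and both this element and its differential lie in $A_{t-m}\subset A_{t-(m-i)-1}$. Hence it belongs to $F_tA$, and its class in $\gr^F_tA$ is killed by $\kappa$. The remaining claims are immediate from the definitions.
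\end{proof}

\subsection{The perturbed differential}\label{section perturbation}
Let $\cO:=\F[z_1,\dots,z_e]$, where each $z_i$ has degree two and weight zero. We treat $\cO$ as a ring of scalars and extend $\partial,\pi,\iota,h$ and $\kappa$ linearly. The purpose of these scalars is to allow us to center the model at an arbitrary point of $\F^e$.

Suppose that $d=\partial+\delta$ is a differential on $F_tM$ or on $F_tM\otimes\cO$ such that $\delta$ strictly lowers the weight. We will repeatedly use two observations. Firstly,
\begin{equation}\label{normalization}
\text{every }m\text{ differs by a coboundary from an element killed by }h.
\end{equation}
Indeed, (\ref{contraction}) gives $h(m-dhm)=-h\delta hm$. Thus replacing $m$ by $m-dhm$ lowers the weight of $hm$, and the process terminates. Secondly, (\ref{contraction}) shows that
\begin{equation}\label{basic identity}
(1+h\delta)m=\iota\pi m+hdm\qquad\text{whenever }hm=0.
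\end{equation}
Notice that $1+h\delta$ is invertible, with inverse the finite sum $\sum_i(-h\delta)^i$.

The following is the filtered model of Halperin and Stasheff \cite{HS}, adapted to $\cE$-algebras.

\begin{prop}\label{prop model}
There is an $\cO$-linear derivation $\delta$ of $M\otimes\cO$ of cohomological degree one which strictly lowers the weight, and a filtered $\cO$-linear algebra map $\varphi:M\otimes\cO\ra A\otimes\cO$, such that:
\begin{enumerate}[(a)]
\item $d:=\partial+\delta$ is a differential, $\varphi$ is a cochain map and $\kappa\circ\gr\varphi=\pi$,
\item $\delta a_i=\delta x_i=0$, and $\varphi(a_i)$ and $\varphi(x_i)+z_i$ are cocycles in $N^\ast(BK)$ which represent $a_i$ and $x_i$, and
\item $h\delta w=0$ for every generator $w$.
\end{enumerate}
In particular, $\varphi$ is a quasi-isomorphism on each step of the filtration.
\end{prop}

\begin{proof}
The last claim follows from (a), since $\kappa$ and $\pi$ are quasi-isomorphisms. We define $\delta$ and $\varphi$ on $a_i$ and $x_i$ by (b). As $z_i$ has weight zero, this is consistent with (a).

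Let $w$ be any other generator, of weight $t$, and assume that $\delta$ and $\varphi$ are defined on the generators of smaller weight. Then they are defined on $\partial w$, and $\varphi$ is a quasi-isomorphism on $F_{t-1}$. The class of $\varphi(\partial w)$ in $\gr^F_t$ is a cocycle killed by $\kappa$. Since $\kappa$ is a surjective quasi-isomorphism, there is $b\in F_tA\otimes\cO$ such that
$$\kappa[b]=\pi w\qquad\text{and}\qquad\varphi(\partial w)-db\in F_{t-1}A\otimes\cO.$$
The cocycle $d\partial w=\delta\partial w$ lies in $F_{t-1}$, and $\varphi$ maps it to the coboundary of $\varphi(\partial w)-db$. Hence $d(\partial w+m)=0$ for some $m\in F_{t-1}M\otimes\cO$. Then $\varphi(\partial w+m)-db$ is a cocycle in $F_{t-1}A\otimes\cO$, and after changing $m$ by a cocycle we may assume that it equals $db'$ with $b'\in F_{t-1}A\otimes\cO$. We are still free to change $m$ by a coboundary of $F_{t-1}M\otimes\cO$, adjusting $b'$ accordingly, so by (\ref{normalization}) we can arrange that $hm=0$. We put $\delta w:=m$ and $\varphi(w):=b+b'$.
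\end{proof}

For $y\in Y$, we denote by
\begin{equation}\label{polynomials}
f_y\in\cO
\end{equation}
the coefficient of $1\in S$ in $\pi\delta y\in S\otimes\cO$, and we extend $y\mapsto f_y$ linearly to the span of $Y$. Each $f_y$ with $y\in Y$ is homogeneous of cohomological degree $\deg y+1$, and so it vanishes at the origin.

\section{The rank bound}\label{section rank}
We will now specialize the model at a point $\lambda\in\F^e$. In Section \ref{section height} we will define a second filtration on $M$, and in Section \ref{section unit} we will show that the differential raises it if the polynomials (\ref{polynomials}) vanish at $\lambda$. In Section \ref{section invariance} we will use the action of $G$ to reduce the number of equations. The main results are proved in Sections \ref{section support} and \ref{section spheres}.

\subsection{The height and the second filtration}\label{section height}
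Put $d_0:=1$, which is the degree of the classes $a_i$. We define integers $c_0,\dots,c_\ell$ by $c_0:=1$ and
\begin{equation}\label{height}
c_i:=\max\{c_\alpha+c_\beta:\ 0\le\alpha,\beta<i,\ d_\alpha+d_\beta\le d_i+1\}.
\end{equation}
The pair $(0,i-1)$ is always allowed, so $c_{i-1}+1\le c_i\le2c_{i-1}$. We call $c:=c_\ell$ the \textit{height} of $d_1,\dots,d_\ell$.

\begin{ex}\label{example height}
\begin{enumerate}
\item We always have $c\le2^\ell$.
\item If $d_\ell<2d_1-1$, then one of the indices $\alpha,\beta$ in (\ref{height}) has to be zero, and so $c=\ell+1$.
\end{enumerate}
\end{ex}

From now on we assume that
\begin{equation}\label{assumption}
p>2c.
\end{equation}
We assign to the variables the rational numbers
$$\nu(a_i):=1-\frac2p,\qquad\nu(x_i):=2-\frac4p,\qquad\nu(y):=1-\frac{2c_i}p\quad\text{for }y\in Y,\ \deg y=d_i.$$
By (\ref{assumption}), they are all positive. We extend $\nu$ additively to a grading of $S$ and $M$, where a generator $w\in W_n(v)$ has $\nu(w):=n\nu(v)-\rho(w)$ and an operation of degree $i$ has $\nu=-i$. Then $\pi$ and $\iota$ preserve $\nu$, $\partial$ raises it by one and $h$ lowers it by one. We write $M^{\ge u}$ and $M^{>u}$ for the spans of the homogeneous elements with $\nu\ge u$ and $\nu>u$, respectively, and similarly for $S$. Thus $S=S^{\ge0}$.

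\begin{lemma}\label{lemma degrees}
\begin{enumerate}[(a)]
\item Every higher generator $w$ satisfies $\nu(w)\le-1$.
\item If $y\in Y$, then $\pi\delta y-f_y\in S^{\ge\nu(y)+1}\otimes\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w\in W_n(v)$ with $n\ge p$, and let $j$ be as in Lemma \ref{lemma cells}. In all cases $\nu(v)\le j(1-2/p)$, and hence
$$\nu(w)\le nj(1-2/p)-j(n-1)=j(1-2n/p)\le-1.$$

(b) Let $\deg y=d_i$, so that $\nu(y)+1=2-2c_i/p$, and consider a monomial of $S$, different from $1$, which occurs in $\pi\delta y$. Its degree is even and at most $d_i+1$, and its weight is smaller than $3d_i$. If it contains one of $x_1,\dots,x_e$, then it has $\nu\ge2-4/p$, which suffices because $c_i\ge2$. Otherwise it contains at least two odd variables. Their values of $\nu$ are $1-2c_\alpha/p$ and $1-2c_\beta/p$, where $\alpha,\beta<i$ by the bound on the weight and $d_\alpha+d_\beta\le d_i+1$ by the bound on the degree. By (\ref{height}), the sum of these two values is at least $2-2c_i/p$, and the remaining variables can only increase $\nu$.
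\end{proof}

\subsection{The unit is not a coboundary}\label{section unit}
Fix $\lambda\in\F^e$ and substitute $z=\lambda$ in Proposition \ref{prop model}. We obtain a differential $d=\partial+\delta$ on $M$ and an algebra map $\varphi:M\ra A$, which we denote by the same letters. Only the parity of the cohomological degree survives the substitution. We still have $\kappa\circ\gr\varphi=\pi$, so $\varphi:F_tM\ra F_tA$ is a quasi-isomorphism for each $t$.

Let $1\le t\le\infty$. We say that $\lambda$ is $t$-\textit{admissible} if $f_y(\lambda)=0$ for all $y\in Y$ of weight $<t$. We denote by $M_{<t}$ the subalgebra generated by the generators of weight $<t$. It is stable under $d$ and contains $F_{t-1}M$. For $t=\infty$, both of these spaces are understood to be $M$.

\begin{prop}\label{prop filtered}
Suppose that $\lambda$ is $t$-admissible. Then:
\begin{enumerate}[(a)]
\item $\delta(M_{<t}\cap M^{\ge u})\subset M^{\ge u+1}$ for every $u$,
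\item $\delta y\in f_y(\lambda)+M^{\ge\nu(y)+1}$ for every $y\in Y$ of weight at most $t$, and
\item if $m\in F_{t-1}M$, $\gamma\in\F$ and $dm\in\gamma+M^{>0}$, then $\gamma=0$.
\end{enumerate}
\end{prop}

\begin{proof}
It is enough to consider finite $t$. We prove (a) and (b) by induction, (a) being trivial for $t=1$. Assume that (a) holds for $t$. Then $h\delta$, and hence also $(1+h\delta)^{-1}$, preserves the $\nu$-filtration of $F_{t-1}M$. Let $w$ be a generator of weight $t$. We have $\delta w\in F_{t-1}M$, $h\delta w=0$ and $d\delta w=-d\partial w=-\delta\partial w$. Thus (\ref{basic identity}) gives
\begin{equation}\label{recursion}
\delta w=(1+h\delta)^{-1}\big(\iota\pi\delta w-h\delta\partial w\big).
\end{equation}
As $\partial w\in M_{<t}$, the element $h\delta\partial w$ lies in $M^{\ge\nu(w)+1}$.

If $w$ is a higher generator, then $\iota\pi\delta w\in M^{\ge0}\subset M^{\ge\nu(w)+1}$ by Lemma \ref{lemma degrees}(a), and so $\delta w\in M^{\ge\nu(w)+1}$. If $w=y\in Y$, then Lemma \ref{lemma degrees}(b), (\ref{recursion}) and $\delta(1)=0$ prove (b) for $y$. For generators in $Y$ of smaller weight, (b) is known from the previous steps. Finally, $\delta a_i=\delta x_i=0$. Hence, if $\lambda$ is $(t+1)$-admissible, then $\delta$ raises $\nu$ by at least one on all generators of weight at most $t$. Since $\delta$ is a derivation, this is (a) for $t+1$.

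To prove (c), we may assume by (\ref{normalization}) that $hm=0$. The part of $M$ of weight zero is spanned by $1$, so $h(1)=0$ and $hdm\in M^{>-1}$. Also $\iota\pi m\in M^{\ge0}$. Now (\ref{basic identity}) shows that $m\in M^{>-1}$. Therefore $dm\in M^{>0}$, and as $\nu(1)=0$ this forces $\gamma=0$.
\end{proof}

\subsection{Invariance of the equations}\label{section invariance}
Let $Q^i$ be the space of indecomposables of $H^\ast(X)$ in degree $d_i$ and put $Q:=\bigoplus_iQ^i$. These are $G$-modules. As a vector space, we identify $Q^i$ with the span of the elements of $Y$ of degree $d_i$.

\begin{prop}\label{prop invariance}
Put $t:=3d_i$ and suppose that $\lambda$ is $t$-admissible. Then the linear form $Q^i\ra\F$, $y\mapsto f_y(\lambda)$, is $G$-invariant.
\end{prop}

\begin{proof}
Fix $g\in G$. We will first construct a map of differential algebras $\Phi:M_{<t}\ra M$ which preserves both filtrations and is such that $\varphi\Phi$ and $g\varphi$ induce the same map $H^\ast(F_{t-1}M)\ra H^\ast(F_{t-1}A)$.

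Let $\epsilon_0,\epsilon_1:A\otimes N^\ast(\Delta^1)\ra A$ be the restrictions to the two vertices, and consider the $\cE$-algebra
$$P:=\{(m,\eta)\in M\times\big(A\otimes N^\ast(\Delta^1)\big):\ \varphi(m)=\epsilon_0(\eta)\}$$
with the weight filtration induced from $M$ and $A$. On each step of this filtration, $\epsilon_1:P\ra A$ is a surjective quasi-isomorphism, and its kernel projects onto the corresponding step of $M$. We lift $g\varphi$ along $\epsilon_1$ to an algebra map $\Psi:M_{<t}\ra P$ by induction on the weight of the generators, and we let $\Phi$ be the first component of $\Psi$. As $\epsilon_0$ and $\epsilon_1$ agree on cohomology in each step of the filtration, $\Phi$ will have the required effect on cohomology.

If $w$ is one of $a_1,\dots,a_e,x_1,\dots,x_e$, then $g\varphi(w)=\varphi(w)$ and we put $\Psi(w):=(w,\varphi(w)\otimes1)$. Let $w$ be any other generator, of weight $t'<t$. Since $\epsilon_1$ is a surjective quasi-isomorphism, there is $\Psi(w)\in F_{t'}P$ with
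$$d\Psi(w)=\Psi(dw)\qquad\text{and}\qquad\epsilon_1\Psi(w)=g\varphi(w).$$
We may add to $\Psi(w)$ the coboundary of any element of $F_{t'}P\cap\ker\epsilon_1$, so by (\ref{normalization}) we can arrange that $h\Phi(w)=0$. Then (\ref{basic identity}) gives
$$\Phi(w)=(1+h\delta)^{-1}\big(\iota\pi\Phi(w)+h\Phi(dw)\big).$$
By Proposition \ref{prop filtered}(a) and the induction hypothesis, $h\Phi(dw)\in M^{\ge\nu(w)}$. We claim that also $\pi\Phi(w)\in S^{\ge\nu(w)}$. For a higher generator this is clear, as $\nu(w)<0$. If $w\in Y$, then each monomial of $\pi\Phi(w)$ is odd and has weight at most $\omega(w)$. It therefore contains an odd variable $v$ with $\omega(v)\le\omega(w)$, and $\nu(v)\ge\nu(w)$ because the sequence $c_0,\dots,c_\ell$ is increasing. This proves the claim. Hence $\Phi(w)\in M^{\ge\nu(w)}$, which completes the construction of $\Phi$.

Now let $y\in Y$ have degree $d_i$, and write $gy=y'+\sigma$ in $H^\ast(X)$, where $y'\in Q^i$ and $\sigma$ is a polynomial in the elements of $Y$ of smaller degree. Using the associative product, we regard $\sigma$ as an element of $M_{<t}\cap M^{\ge0}$ with $\partial\sigma=0$. The elements $g\varphi(y)$ and $\varphi(y'+\sigma)$ define cocycles in $\gr_t^FA$ with the same image under $\kappa$. So they are cohomologous in $\gr^F_tA$, and their differentials $g\varphi(\delta y)$ and $\varphi(\delta y'+\delta\sigma)$ are cohomologous in $F_{t-1}A$. It follows that
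$$\Phi(\delta y)-\delta y'-\delta\sigma$$
is a coboundary in $F_{t-1}M$. By parts (a) and (b) of Proposition \ref{prop filtered}, this element belongs to $f_y(\lambda)-f_{y'}(\lambda)+M^{\ge1}$. By part (c), we conclude that $f_y(\lambda)=f_{y'}(\lambda)$.
\end{proof}

\subsection{The support of the equivariant cohomology}\label{section support}
Let $J$ be the kernel of the natural map $\F[x_1,\dots,x_e]\ra H^\ast_K(X)$.

\begin{thm}\label{thm support}
Let $X$ be a $G$-space such that $H^\ast(X)$ is an exterior algebra on finitely many classes of odd degree. Let $c$ be the height of the degrees of these classes and assume that $p>2c$. If a subgroup $K\subset G$ of rank $e$ acts trivially on $H^\ast(X)$, then the Krull dimension of $\F[x_1,\dots,x_e]/J$ is at least $e-\dim Q_G$.
\end{thm}

\begin{proof}
Choose a subset $Y'\subset Y$ which maps to a basis of $Q_G=\bigoplus_i(Q^i)_G$, and put
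$$Z:=\{\lambda\in\F^e:\ f_y(\lambda)=0\text{ for all }y\in Y'\}.$$
This set contains the origin, and so by Krull's theorem $\dim Z\ge e-\dim Q_G$. It remains to show that every homogeneous polynomial $R\in J$ vanishes on $Z$.

Let $\lambda\in Z$. If $\lambda$ is $3d_i$-admissible, which is automatic for $i=1$, then by Proposition \ref{prop invariance} the form $y\mapsto f_y(\lambda)$ on $Q^i$ factors through $(Q^i)_G$. It vanishes on a basis of this space and hence it is zero. By induction on $i$, we see that $\lambda$ is $\infty$-admissible.

Order the factors in each monomial of $R$ and use the associative product to form the cocycle
$$R(x_1+\lambda_1,\dots,x_e+\lambda_e)\in R(\lambda)+M^{>0}.$$
By Proposition \ref{prop model}(b), its image under $\varphi$ represents the image of $R$ in $H^\ast_K(X)$, which is zero. As $\varphi$ is a quasi-isomorphism, the cocycle is a coboundary in $M$. Proposition \ref{prop filtered}(c) with $t=\infty$ now gives $R(\lambda)=0$.
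\end{proof}

\subsection{Products of spheres}\label{section spheres}
As in \cite{AB}, the part of the group which acts non-trivially on homology is controlled by integral representation theory.

\begin{lemma}\label{lemma lattice}
Let $L$ be a $\Z G$-module which is free abelian of rank $k$, and let $s$ be the rank of the image of $G$ in $\mathrm{GL}(L)$. Then $\dim(L\otimes\F)_G\le k-(p-2)s$.
\end{lemma}

\begin{proof}
Intersecting $L$ with a composition series of $L\otimes\Q$, we obtain a filtration of $L$ whose quotients are rationally irreducible lattices. Let $u$ be the number of non-trivial quotients. Each of them is isomorphic to an ideal of $\Z[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity and $G$ acts through a non-trivial character. So it has rank $p-1$, and its coinvariants are isomorphic to $\Z[\zeta]/(\zeta-1)=\F_p$. Since taking coinvariants is right exact, we get
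$$\dim(L\otimes\F)_G\le k-(p-1)u+u.$$
The module $L\otimes\Q$ is semisimple, so the kernel of the action is the intersection of the kernels of the $u$ characters. Hence $s\le u$.
\end{proof}

\begin{thm}\label{main theorem}
Let $G=(\Z/p)^r$ and let $X$ be a finite dimensional $G$-CW complex which is homotopy equivalent to a product of $k$ odd dimensional spheres. Let $d_1<\dots<d_\ell$ be the distinct dimensions of the spheres and let $c$ be their height. Assume that $p>2c$, which holds in particular if $p>2^{\ell+1}$. Let $s$ be the rank of the image of $G$ in the automorphism group of $H^\ast(X;\Z)$.
\begin{enumerate}[(a)]
\item Some point of $X$ has an isotropy group of rank at least $r-k+(p-3)s$.
\item If the action is free, then $r\le k$, and $r=k$ is possible only if $G$ acts trivially on $H^\ast(X;\Z)$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Let $K$ be the kernel of the action on $H^\ast(X;\Z)$, so that $e=r-s$, and let $L\cong\Z^k$ be the module of indecomposables of $H^\ast(X;\Z)$. An element of $G$ which is trivial on $L$ acts on the free abelian group $H^\ast(X;\Z)$ unipotently and with finite order, hence trivially. So $K$ is also the kernel of the action on $L$. We have $Q=L\otimes\F$, and Theorem \ref{thm support} together with Lemma \ref{lemma lattice} shows that the subalgebra $\F[x_1,\dots,x_e]/J$ of $H^\ast_K(X)$ has Krull dimension at least
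$$r-s-k+(p-2)s=r-k+(p-3)s.$$
Since $X$ is finite dimensional and has finite dimensional cohomology, Quillen's theorem \cite[Theorem 7.7]{Q} applies. It states that the order of the pole at $1$ of the Poincar\'e series of $H^\ast_K(X)$ is the largest rank of a subgroup of $K$ which has a fixed point in $X$. This order is at least the Krull dimension of the subalgebra above, and (a) follows.

(b) By (a), we have $r\le k-(p-3)s$. As $c\ge2$, the assumption $p>2c$ gives $p\ge5$, and both claims follow.
\end{proof}

\end{document}
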